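\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\def\Q{\mathbb{Q}}\def\Z{\mathbb{Z}}\def\R{\mathbb{R}}\def\C{\mathbb{C}}
\def\A{\mathbb{A}}\def\T{\mathbb{T}}\def\N{\mathbf{N}}\def\M{\mathcal{M}}\def\L{\mathcal{L}}
\def\a{\mathfrak{a}}\def\b{\mathfrak{b}}\def\c{\mathfrak{c}}\def\l{\mathfrak{l}}
\def\m{\mathfrak{m}}\def\n{\mathfrak{n}}\def\p{\mathfrak{p}}\def\D{\mathfrak{D}}
\def\dv{\operatorname{div}}\def\ord{\operatorname{ord}}\def\dR{\mathrm{dR}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}

\begin{document}
\title{A $p$-adic averaged Colmez formula}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E$ be a CM field with maximal real subfield $F\neq\Q$, and let $p$ be an odd prime at which the $p$-adic $L$-function of $E/F$ has no trivial zero. We express its logarithmic derivative at $s=0$, up to the logarithm of an algebraic number, through crystalline periods of abelian varieties with complex multiplication by $E$. This extends Ogus' $p$-adic Chowla--Selberg formula to CM fields which need not be abelian over $\Q$, and complements the Gross--Stark formula.
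\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $p$ be an odd prime, $F$ a totally real field of degree $d$, and $E/F$ a totally imaginary quadratic extension with character $\chi$. Regard $\bar\Q$ as a subfield of both $\C$ and $\bar\Q_p$. When $F=\Q$, the Chowla--Selberg formula expresses $L'(0,\chi)/L(0,\chi)$ through the periods of a CM elliptic curve. Colmez \cite{Col} conjectured a generalization to all CM fields. Its average over CM types, which again concerns $L'(0,\chi)/L(0,\chi)$, was proved by Andreatta--Goren--Howard--Madapusi Pera \cite{AGHM} and by Yuan--Zhang \cite{YZ}.

The corresponding $p$-adic problem has two cases. If some prime of $F$ above $p$ splits in $E$, the $p$-adic $L$-function vanishes at $0$, and its leading term is given by Gross' conjecture \cite{Gr81}, now a theorem \cite{DDP,DKV}. If none splits, the CM abelian varieties have supersingular reduction, and the derivative should involve their crystalline periods. For $F=\Q$ this follows from the work of Ogus \cite{Og} and Coleman \cite{Cole} on Fermat curves, together with \cite{FG}. Kashio and Yoshida \cite{KY,Ka} have made conjectures of this kind over any $F$, but Fermat curves only reach fields which are abelian over $\Q$.

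In this paper we prove an averaged formula in the second case for every $E$ with $d\geq2$. We begin with the two sides of the formula.

\subsection{Crystalline periods}
Assume from now on that no prime of $F$ above $p$ splits in $E$. Let $\sigma:F\to\bar\Q$ be an embedding. Choose CM types $\Phi,\Phi'$ of $E$ which differ only above $\sigma$, and let $\iota\in\Phi$ be the embedding above $\sigma$. Let $A,A'$ be abelian varieties over $\bar\Q$ with CM by $E$, of types $\Phi,\Phi'$. Choose $\bar\Q$-bases $\eta,\eta'$ of the $\iota$-eigenlines in $H^1_\dR(A)$ and $H^1_\dR(A')$. Thus $\eta$ is holomorphic and $\eta'$ is not.

The reductions $\bar A,\bar A'$ over $\bar{\mathbb F}_p$ are supersingular. By Skolem--Noether there is an $E$-linear quasi-isogeny $b:\bar A'\to\bar A$, unique up to $E^\times$. It acts on de Rham cohomology over $\bar\Q_p$ through the comparison with crystalline cohomology \cite{BO}. Define $\Omega_\sigma\in\bar\Q_p^\times$ by
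\[b^*\eta=\Omega_\sigma\,\eta'.\]
This is a $p$-adic period in the sense of Andr\'e \cite{An}. Modulo $\bar\Q^\times$ it depends only on $E$ and $\sigma$ (Proposition \ref{period}).

\subsection{The $p$-adic $L$-function}
Let $\omega$ be the Teichm\"uller character, and write $L_p(s)=L_p(s,\chi\omega)$ for the $p$-adic $L$-function of Deligne and Ribet \cite{DR}. For positive integers $k\equiv1\pmod{p-1}$,
\[L_p(1-k)=L(1-k,\chi)\prod_{\p\mid p}\left(1-\chi(\p)\N\p^{k-1}\right).\]
Our assumption on $p$ says exactly that $L_p(0)\neq0$. Let $\log_p$ be Iwasawa's logarithm, and let $\L=\log_p(\bar\Q^\times)$, a countable $\Q$-vector space.

\begin{theorem}\label{main}
If $d\geq2$, $p$ is odd and $L_p(0)\neq0$, then
\[\frac{L_p'(0)}{L_p(0)}\equiv\sum_{\sigma:F\to\bar\Q}\log_p\Omega_\sigma\pmod{\L}.\]
\end{theorem}

\begin{remark}
There may be any number of primes above $p$, and they may ramify in $F/\Q$ and in $E/F$.
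\end{remark}

\begin{remark}
Rescaling the bases changes the right side by an arbitrary element of $\L$. We do not determine the algebraic number that would appear for integrally normalized bases. Nor do we prove the conjectures of \cite{KY,Ka}, which treat one embedding at a time and allow characters of any order.
\end{remark}

\subsection{Applications}
The left side of Theorem \ref{main} depends only on the representation $\mathrm{Ind}_F^\Q\chi$, and the kernel of $\log_p$ consists of algebraic numbers. We therefore get relations between periods of different fields.

\begin{corollary}
The class of $\prod_\sigma\Omega_\sigma$ in $\bar\Q_p^\times/\bar\Q^\times$ depends only on $\mathrm{Ind}_F^\Q\chi$. For example, it is the same for a non-Galois quartic CM field and for its reflex field.
\end{corollary}

Proposition \ref{period} also identifies $\Omega_\sigma$ with the derivative of the $p$-adic uniformization of a Shimura curve at a CM point. So Theorem \ref{main} is a Chowla--Selberg formula for these Mumford curves.

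\subsection{Related work}
Pairs of CM types differing at one place, and their relation to Shimura curves, come from \cite{YZ}. Ordinary projections of derivatives of Eisenstein families appear in the $p$-adic Gross--Zagier formula of Perrin-Riou \cite{PR}, extended to non-split primes by Disegni \cite{Di}. They also appear in the work of Darmon--Pozzi--Vonk \cite{DPV}, and Daas \cite{Da} used a related deformation to factor values of $p$-adic theta functions at CM points of two different fields. Our archimedean computation follows Gross and Zagier \cite{GZ1,GZ}, and we organize the sums by Jacquet's orbital integrals \cite{Ja}. As far as we know, Theorem \ref{main} is new already for non-Galois quartic fields.

\subsection{Proof outline}
In Section \ref{padic} we write $L_p'(0)$ as a limit of logarithms of explicit rational numbers $A_n$. In Section \ref{complex} we find the real logarithms of the same numbers in the derivative of a real analytic Eisenstein series. In Section \ref{cycles} we define values $J_{\D,n}$ of rational functions at CM cycles on a finite collection of Shimura curves. Section \ref{infinite} turns the real formula into an identity of rational numbers relating $A_n$ to the $J_{\D,n}$, to which $\log_p$ can be applied. No intersection theory is needed.

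Section \ref{periods} recognizes $\Omega_\sigma$ on the Shimura curves. We prove the theorem in Section \ref{proof}, using a computation of $\log_pJ_{\D,n}$ which is carried out in the final section. The periods come from self-intersections of the CM cycles. The other terms cancel when we sum over all the curves.

\section{The $p$-adic Eisenstein family}\label{padic}

\subsection{Notation}
Let $\Sigma$ be the set of finite primes of $F$ which divide $p$ or ramify in $E$, and let $\mathfrak r$ be the product of those which do both. For an integral ideal $\a$ put
\[r_s(\a)=\sum_{\b\mid\a,\ (\b,p)=1}\chi(\b)\N\b^s,\qquad r=r_0,\qquad\delta(\a)=\prod_{\b\mid\a,\ (\b,p)=1}\N\b^{\chi(\b)}.\]
On non-integral ideals set $r_s=0$ and $\delta=1$. The derivative of $r_s(\a)$ at $s=0$ is the logarithm of $\delta(\a)$, in both the complex and the $p$-adic sense.

Fix a prime $\n=(\nu)$ with $\nu\gg0$ and $\nu\equiv1$ modulo $p$ times the conductor of $\chi$. Fix an ideal $\mathfrak N$, divisible by $\n$, $p$ and the conductor, such that the finitely many families of modular forms written down in Sections \ref{padic} and \ref{complex} have level $\Gamma(\mathfrak N)$. Then fix a prime $\l=(\lambda)$ with $\lambda\gg0$ and $\lambda\equiv1\pmod{\mathfrak N}$. Both $\n$ and $\l$ split in $E$.

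The weight two Hecke operator acts on functions $c$ of integral ideals by $(T_\l c)(\m)=c(\m\l)+\N\l\,c(\m\l^{-1})$. Let $P\in\Z[X]$ be non-zero. Each statement below holds as soon as $P$ is divisible by a certain non-zero polynomial, and we take $P$ divisible by all of these. For even $n\geq2$, let
\[\langle c\rangle_n=\text{the average of }(P(T_\l)^2c)(\c p^n)\text{ over the divisors }\c\text{ of }\mathfrak r.\]

\begin{lemma}\label{mu}
The integer $\mu=\langle r\rangle_n$ is independent of $n$ and non-zero.
\end{lemma}

\begin{proof}
We have $r(\c p^n\l^j)=j+1$. On the tree of $\mathrm{PGL}_2(F_\l)$, the operator $T_{\l^j}$ sums over the vertices at distance $j,j-2,\dots$. So $j+1$ is the value of $T_{\l^j}1_{\mathcal A}$ on an apartment $\mathcal A$. Hence $\mu=\|P(T_\l)1_{\mathcal A}\|^2$, the norm being taken on the quotient of the tree by a unit translation along $\mathcal A$. The function $P(T_\l)1_{\mathcal A}$ is non-zero at distance $\deg P$ from $\mathcal A$.
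\end{proof}

For $\xi\in F\setminus\{0,1\}$ and $\m$ prime to $\n$, put
\[\kappa(\xi)=\frac{\xi}{\xi-1},\qquad w(\m,\xi)=r(\xi\m\n^{-1})\,r((1-\xi)\m),\qquad w_n(\xi)=\langle w(\cdot,\xi)\rangle_n.\]
Let $\Xi$ be the set of $\xi$ with $\xi(1-\xi)\gg0$. Let $\Xi_\sigma$ be the set of $\xi$ for which $\xi(1-\xi)$ is negative exactly at the real place $\sigma$. Define the finite product
\[A(\m)=\prod_{\xi\in\Xi}\delta(\xi\m\n^{-1})^{r((1-\xi)\m)}\,\delta((1-\xi)\m)^{-r(\xi\m\n^{-1})},\]
and let $A_n=\langle A\rangle_n$, formed multiplicatively in $\Q_{>0}\otimes\Q$.

\subsection{The derivative in the weight}

\begin{proposition}\label{plimit}
The sequence $\log_pA_{n!}$ converges, and
\[\lim_{n\to\infty}\log_pA_{n!}\equiv2^{-d}\mu L_p'(0)\pmod\L.\]
\end{proposition}

\begin{proof}
Fix $\c\mid\mathfrak r$. For positive $k\equiv1\pmod{p-1}$, the series
\[E_k(z)=2^{-d}L_p(1-k)+\sum_{a\gg0}r_{k-1}(a\c)q^a\]
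is a component of the ordinary Hilbert Eisenstein series of weight $k$ and character $\chi$. After multiplication by an Iwasawa function not vanishing at $k=1$, these series form a $\Lambda$-adic family \cite[\S3]{DDP}. So do the forms
\[G_k(z)=E_k(\nu z)E_1(z)-E_1(\nu z)E_k(z)\]
of weight $k+1$. Note that $G_1=0$. Let $G'$ be the derivative of $G_k$ at $k=1$.

Let $e=\lim U_p^{n!}$. By Hida theory \cite{Hi}, \cite[\S1]{Wi}, the ordinary $\Lambda$-adic forms of a given level form a finite $\Lambda$-module, and their systems of eigenvalues specialize in weight two to classical ones. Thus $eG_k$ is killed by a monic polynomial in $T_\l$ over $\Lambda$ whose roots at $k=1$ are algebraic. Dividing by $k-1$ and letting $k\to1$ gives $P(T_\l)eG'=0$.

Let $t\gg0$ be an integer prime to $\n$, and put $\m=t\c$. Write the solutions of $\nu a+b=t$ as $\nu a=\xi t$, $b=(1-\xi)t$. The value $\xi=1$ does not occur, so the $t$-th coefficient of $G'$ is
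\[\log_pA(\m)-2^{-d}L_p'(0)\,r(\m)-2^{-d}L_p(0)\log_p\delta(\m).\]
The bracket $\langle\cdot\rangle_{n!}$ of this function tends to $0$. Finally $L_p(0)$ is rational, and $\langle\log_p\delta\rangle_n$ is an element of $\L$ independent of $n$.
\end{proof}

\section{Fourier expansion of the complex derivative}\label{complex}

For $\rho>0$ and $s\geq0$ put
\[k_s(\rho)=\int_1^\infty\frac{dx}{x(1+\rho x)^{1+s}},\qquad\text{so that}\quad k_0(\rho)=\log(1+1/\rho).\]
For $\xi\in\Xi_\sigma$, put $K_s(\xi)=k_s(-\xi_\sigma)$ if $\xi_\sigma<0$, and $K_s(\xi)=-k_s(\xi_\sigma-1)$ if $\xi_\sigma>1$. The series $\sum_{\Xi_\sigma}w_n(\xi)K_s(\xi)$ converges absolutely for $s>0$. Indeed, it runs over lattice points with $d-1$ bounded coordinates, and $w_n(\xi)\ll(1+|\xi_\sigma|)^\epsilon$.

\begin{proposition}\label{real}
There are $c,c'\in\R$ such that for all even $n\geq2$,
\[2\log A_n=\sum_{\xi\in\Xi}w_n(\xi)\log|\N\kappa(\xi)|+\lim_{s\to0^+}\sum_\sigma\sum_{\xi\in\Xi_\sigma}w_n(\xi)K_s(\xi)+c+c'n.\]
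\end{proposition}

\begin{proof}
Fix $\c\mid\mathfrak r$ and let $\mathfrak d$ be the different of $F$. For an ideal $\a$ and $\alpha\in\a$, put $\varepsilon_\a(\alpha)=\chi(\alpha\a^{-1})\operatorname{sgn}\N\alpha$ if $\alpha\a^{-1}$ is prime to $p$, and $\varepsilon_\a(\alpha)=0$ otherwise. This is a periodic function of $\alpha$. Consider Hecke's Eisenstein series of weight one,
\[\sum_{[\a]}\N\a^{1+2s}\sum_{(\alpha,\beta)\in(\a\times\a\c\mathfrak d^{-1})/\mathcal O_F^\times}\frac{\varepsilon_\a(\alpha)\,\N y^s}{\N(\alpha z+\beta)\,|\N(\alpha z+\beta)|^{2s}}.\]
By Poisson summation in $\beta$, a constant multiple of it is
\[E(z,s)=\N y^{-s}\Big(L^{(p)}(2s,\chi)V_s(0)^d+\sum_{a\neq0}r_{-2s}(a\c)\prod_\sigma V_s(a_\sigma y_\sigma)\,e^{2\pi i\operatorname{Tr}(ax)}\Big).\]
Here $L^{(p)}$ omits the Euler factors above $p$, and
\[V_s(t)=\frac{(2\pi)^{2s}e^{2\pi t}}{\Gamma(1+s)\Gamma(s)}\int_{\max(0,t)}^\infty e^{-4\pi u}u^s(u-t)^{s-1}\,du.\]
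We have $V_0(0)=1/2$. Up to $O(s^2)$, the function $e^{2\pi t}V_s(t)$ equals $(\pi t)^s/\Gamma(1+s)$ for $t>0$, and $s\,\mathcal E(4\pi|t|)$ for $t<0$, where $\mathcal E(u)=\int_1^\infty e^{-ux}dx/x$.

It follows that $E(z,0)=E_1(z)$. The derivative $E'$ at $s=0$ has constant term in the span of $1$ and $\log\N y$. Its coefficient of $q^a$ is
\[\begin{cases}-2\log\delta(a\c)+r(a\c)(\log\N a+c_0)&\text{if }a\gg0,\\
r(a\c)\,\mathcal E(4\pi|a_\sigma|y_\sigma)&\text{if $a$ is negative exactly at }\sigma,\end{cases}\]
for a constant $c_0$, and it vanishes for other $a\neq0$. Now put
\[G(z)=E'(\nu z)E_1(z)-E_1(\nu z)E'(z)+\log\N\nu\cdot E_1(\nu z)E_1(z).\]
Let $t\gg0$ be an integer prime to $\n$, and put $\m=t\c$ and $u=4\pi ty\in\R_{>0}^d$. The coefficient of $q^t$ in $G$ is
\begin{equation}\label{coeff}
-2\log A(\m)+\sum_{\xi\in\Xi}w(\m,\xi)\log|\N\kappa(\xi)|+\sum_\sigma\sum_{\xi\in\Xi_\sigma}w(\m,\xi)\,\mathcal E_\xi(u_\sigma)+B(t,u).
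\end{equation}
Here $\mathcal E_\xi(u_\sigma)$ is $\mathcal E(-\xi_\sigma u_\sigma)$ if $\xi_\sigma<0$, and $-\mathcal E((\xi_\sigma-1)u_\sigma)$ if $\xi_\sigma>1$. The term $B(t,u)$ comes from $\xi=0$. It is a fixed linear combination of $r(\m)$, $\log\delta(\m)$, $r(\m)\log\N t$ and $r(\m)\log\N u$.

At any cusp, the non-zero frequencies of $E_1$ are totally positive, and those of $E'$ are negative at no more than one place. As $d\geq2$, two such frequencies cannot add up to $0$. So all constant terms of $G$ lie in the span of $1$ and $\log\N y$, and are killed by $(T_\l-1-\N\l)^2$. Thus $(T_\l-1-\N\l)^2G$ is a rapidly decreasing form of weight two.

If such a form has coefficients $c(t,u)$, its holomorphic projection is a cusp form with coefficients
\[\lim_{s\to0^+}\int_{\R_{>0}^d}c(t,u)\,e^{-\operatorname{Tr}u}\,\N u^s\,du;\]
see \cite[IV.6]{GZ} and \cite[Ch.~6]{YZZ}. The operator $T_\l$ acts on $c(t,u)$ through $t$ alone, and $P(T_\l)$ kills the holomorphic cusp forms of our level. Hence this limit vanishes when applied to the bracket $\langle\cdot\rangle_n$ of \eqref{coeff}. The integral of $\mathcal E_\xi(u_\sigma)$ is $\Gamma(1+s)^dK_s(\xi)$. For $t=\lambda^jp^n$, the contribution of $B$ is an affine function of $n$.
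\end{proof}

\section{CM cycles on Shimura curves}\label{cycles}

\subsection{Orbital integrals}
Let $\T=E^\times/F^\times$, a torus over $F$. Give the maximal compact subgroup of each $\T(F_v)$ volume $1$. The group $\T(F)$ is discrete and cocompact in $\T(\A_f)$. Let $\mathcal F$ be a compact open fundamental domain and $v_E$ its volume. If $\varrho$ finite primes ramify in $E/F$, the class number formula for $\T$ \cite{Sh} gives $v_E=2^{1-d-\varrho}L(0,\chi)$. Each inert prime above $p$ contributes a factor $2$ to $L_p(0)$, so
\begin{equation}\label{volume}
2^{\#\Sigma-1}v_E=2^{-d}L_p(0).
\end{equation}

Let $B=E\oplus Ej$ be a quaternion algebra over $F$ containing $E$, and put $H=B^\times/F^\times$. For $\gamma=a+bj$, put $\xi(\gamma)=\mathrm{Nrd}(bj)/\mathrm{Nrd}(\gamma)$. The fibers of $\xi$ over $0$ and $1$ are $\T(F)$ and $\T(F)j$. Every other $\xi\in F$ occurs for exactly one $B$, the cyclic algebra $(E/F,\kappa(\xi))$, and its fiber is a free $\T(F)\times\T(F)$-orbit \cite{Ja}. We then write $\xi\sim B$.

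Over $E$, let $\gamma$ act on $\mathbb P^1$ with coordinate $u$ through $\left(\begin{smallmatrix}a&bj^2\\\bar b&\bar a\end{smallmatrix}\right)$. The fixed points of $\T$ are $0$ and $\infty$, and
\begin{equation}\label{cross}
u(\gamma0)/u(\gamma\infty)=\kappa(\xi(\gamma)).
\end{equation}

Now let $B_v\supset E_v$ be a local quaternion algebra, split if $v\notin\Sigma$. When $B_v$ is split, let $o$ be a vertex of its tree whose maximal order contains $\mathcal O_{E_v}$. Define a function $h_{n,v}$ on $B_v^\times/F_v^\times$ as follows.
\begin{enumerate}
\item If $v\notin\Sigma$ and $v\neq\n$, it is the indicator of the stabilizer of $o$.
\item If $v=\n$, it is the indicator of an Iwahori subgroup containing $\mathcal O_{E_v}^\times$.
\item If $v\in\Sigma$ and $v\nmid p$, it is the indicator of $\{g:v(\xi(g))\geq0\}$.
\item If $v\mid p$ and $B_v$ is a division algebra, it is $1$.
\item If $v\mid p$ and $B_v$ is split, put $N=v(p^n)$. For $v$ inert, it is the indicator of $\{g:d(o,go)\leq N\}$. For $v$ ramified, it is twice the indicator of $\{g:d(o,go)\leq N\text{ and even}\}$.
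\end{enumerate}
Put $h_n=\prod_vh_{n,v}$ and $\tilde h_n=h_n*P(T_\l)^2$.

\begin{lemma}\label{orbital}
If $w_n(\xi)\neq0$ and $\xi\sim B$, then $B$ is split at all finite primes outside $\Sigma$. For any $B$ with this property and any $\gamma\in H$ with $\xi=\xi(\gamma)\neq0,1$,
\[\iint_{\T(\A_f)^2}\tilde h_n(t^{-1}\gamma t')\,dt\,dt'=w_n(\xi).\]
The local factors lie in $\Z[1/2]$. The factor at $\p\mid p$ is $1$ if $v_\p(\xi)\geq-v_\p(p^n)$, which always holds if $B_\p$ is a division algebra. Moreover $\int_{\T(\A_f)}\tilde h_n=\mu$, and $h_{n,\n}$ vanishes on $\T(F_\n)j$.
\end{lemma}

\begin{proof}
If $w_n(\xi)\neq0$ and $v\notin\Sigma$ is inert, then $v(\xi)$ and $v(1-\xi)$ are even. So $\kappa(\xi)$ is a local norm, which gives the first claim. We now compare local factors.

At a split $v$, take $E_v$ diagonal and $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$. Then $\xi=-bc/\det\gamma$ and $1-\xi=ad/\det\gamma$. The two tori and the center shift the valuations of the entries arbitrarily, subject to fixing $v(ad)-v(bc)$. Counting the integral matrices with determinant of valuation $m$ gives $(m+v(\xi)+1)(m+v(1-\xi)+1)$ when both factors are positive, and $0$ otherwise. This is the local factor of $w(\m,\xi)$ when $v(\m)=m$. At $\n$, the extra condition $v(c)\geq1$ replaces $v(\xi)$ by $v(\xi)-1$.

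At a non-split $v$, the group $\T(F_v)$ is compact of volume $1$, so case (3) is immediate. In case (4) the norm form is anisotropic and $p$ is odd, so $v(\xi)\geq0$.

In the remaining cases $E_v/F_v$ is tame, and $\T(F_v)$ fixes a unique point $o_E$ of the tree. It is $o$ if $v$ is inert, and the midpoint of an edge at $o$ if $v$ is ramified. In the tree over $E_v$, the geodesic from $0$ to $\infty$ meets the tree over $F_v$ only at $o_E$. By \eqref{cross} and $1-\kappa(\xi)=(1-\xi)^{-1}$, we get
\[m:=d(o_E,\gamma o_E)=\max(0,-v(\xi)).\]
The local integral is therefore $1_{m=0}$ in case (1). In case (5) it is $1_{m\leq N}$ for $v$ inert, and $\frac12(1_{m\leq N}+1_{m\leq N+1})$ for $v$ ramified. These are the local factors of $w_n$, the last one accounting for the average over $\c$.

Finally, $\int_{\T(F_v)}h_{n,v}=1$ for all $v$, and $T_{\l^j}$ has integral $j+1$ over $\T(F_\l)$. An Iwahori subgroup contains no antidiagonal element.
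\end{proof}

Put $M_n(\gamma)=\iint_{\mathcal F^2}\tilde h_n(t^{-1}\gamma t')\,dt\,dt'$. Unfolding gives
\begin{equation}\label{unfold}
\sum_{\xi(\gamma)=\xi}M_n(\gamma)=w_n(\xi)\quad(\xi\sim B),\qquad\sum_{\gamma\in\T(F)}M_n(\gamma)=v_E\mu,\qquad M_n|_{\T(F)j}=0.
\end{equation}

\subsection{The curves and the cycles}
Let $\D\subset\Sigma$ be a subset with $\#\D+d$ odd. There are $2^{\#\Sigma-1}$ of these. For $v\in\Sigma$ or $v$ real, let $B(v)\supset E$ be the quaternion algebra whose ramification set differs from $\D\cup\{\text{real places}\}$ exactly at $v$. Put $H(v)=B(v)^\times/F^\times$.

For real $\sigma$, the algebras $B(\sigma)\otimes\A_f$ can be identified compatibly with $E$. Let $G$ be their unit group modulo its center. Choose a compact open subgroup $U=\prod U_v$ under which all $h_n$ are right invariant. We take $U_v$ to be the stabilizer of $o$ in cases (1) and (5), and $G_v$ in case (4). We take $U_\n$ torsion free.

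There is a smooth projective curve $X=X_\D$ over $F$, and a pro-\'etale cover $X_\infty\to X$ with an action of $G$, such that for every real $\sigma$,
\begin{equation}\label{cunif}
(X\otimes_\sigma\C)(\C)=H(\sigma)\backslash(\C-\R)\times G/U;
\end{equation}
see \cite[Ch.~3]{YZZ}. The group $H(\sigma)$ acts freely here. We view $\C-\R$ inside the $u$-line, where it is the complement of a circle centered at $0$.

By Skolem--Noether, the fixed points of $\T(F)$ on $X_\infty$ are the points $[0,t]$ and $[\infty,t]$ with $t\in\T(\A_f)$. They form two $\T(\A_f)$-orbits, distinguished by the character through which $\T(F)$ acts on the tangent line. Each orbit is therefore stable under $\mathrm{Gal}(\bar E/E)$. Pick a point $y^+$ in one orbit and $y^-$ in the other. For a finitely supported $h:G/U\to\Z$, put
\[D(h)=\int_{\mathcal F}\sum_{g\in G/U}h(g)\big([y^+tg]-[y^-tg]\big)\,dt,\]
a $\Q$-divisor on $X_E$. Set
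\[D=D(1_U*P(T_\l)),\qquad Z_n=D(h_n*P(T_\l)).\]
For $g\in G_\l$, the multiplicity of $Z_n$ at $[y^\pm tg]$ is $\pm\int_{\T(\A_f)}(h_n*P(T_\l))(t'g)\,dt'$. The opposite orbit does not contribute, because $h_{n,\n}$ vanishes on $\T(F_\n)j$. In particular, \emph{the multiplicities of $Z_n$ on the support of $D$ are independent of $n$}.

We may assume that $P(T_\l)$ kills $\mathrm{Pic}(X_{\bar F})\otimes\Q$. Then $Z_n$ has degree zero on each geometric component, and $D=\dv f$ for some $f\in E(X)^\times\otimes\Q$. Choose algebraic local parameters at the points of $D$, equivariantly for $\mathrm{Gal}(\bar E/E)$. Let $f^*(x)$ be the leading coefficient of $f$ at $x$, and extend $f^*$ multiplicatively to divisors. Define
\[J_{\D,n}=f^*(Z_n)\in E^\times\otimes\Q.\]
Interchanging $y^+$ and $y^-$ does not change $J_{\D,n}$.

\section{Local terms at infinite places}\label{infinite}

\begin{proposition}\label{arch}
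Let $\iota:E\to\C$ lie above $\sigma$. Then
\[\log|\iota J_{\D,n}|+\lim_{s\to0^+}\sum_{\xi\sim B(\sigma)}w_n(\xi)K_s(\xi)\]
is independent of $n$.
\end{proposition}

\begin{proof}
On the upper half plane put $\rho(z,z')=|z-z'|^2/4yy'$. Let $Q_s$ be the Legendre function of the second kind, and let $\Gamma$ be cocompact and torsion free. The kernel $\sum_{\gamma\in\Gamma}2Q_s(1+2\rho(z,\gamma z'))$ has a simple pole at $s=0$ with constant residue. Its constant term is a Green's function with singularity $-\log|z-z'|^2$ \cite[II.2]{GZ}.

We may replace $2Q_s(1+2\rho)$ by $k_s(\rho)$ when pairing divisors of degree zero. Indeed, the two agree at $s=0$, and after scaling one by a factor tending to $1$, their difference is $O(\rho^{-2})$ uniformly in $s\in[0,1]$.

Now sum $k_s(\rho(z,z'))$, with multiplicities, over $z$ in a lift of $Z_n$ and $z'\neq z$ in the preimage of $D$ on the same half plane of \eqref{cunif}. As $s\to0^+$, this sum tends to $-2\log|\iota J_{\D,n}|$ plus a contribution from the common points of $Z_n$ and $D$. That contribution is independent of $n$.

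The pairs $(z,z')$ are indexed by $\gamma\in H(\sigma)$, with weight $M_n(\gamma)$. Put $\xi=\xi(\gamma)$ and use \eqref{cross}. If $\xi_\sigma<0$, then $\gamma$ preserves the two half planes and $\rho(0,\gamma0)=\rho(\infty,\gamma\infty)=-\xi_\sigma$. If $\xi_\sigma>1$, then $\gamma$ interchanges them and $\rho(0,\gamma\infty)=\rho(\infty,\gamma0)=\xi_\sigma-1$; these pairs carry a minus sign. By \eqref{unfold}, the sum is $2\sum_{\xi\sim B(\sigma)}w_n(\xi)K_s(\xi)$.
\end{proof}

\begin{corollary}\label{transfer}
There are $c,c'\in\L$ such that for all even $n\geq2$,
\[2\log_pA_n=\sum_{\xi\in\Xi}w_n(\xi)\log_p\N\kappa(\xi)-\frac12\sum_\D\log_p\N_{E/\Q}J_{\D,n}+c+c'n.\]
\end{corollary}

\begin{proof}
Consider the element
\[R_n=A_n^2\prod_{\xi\in\Xi}|\N\kappa(\xi)|^{-w_n(\xi)}\prod_\D(\N_{E/\Q}J_{\D,n})^{1/2}\in\Q_{>0}\otimes\Q.\]
By Lemma \ref{orbital}, each $\xi\in\Xi_\sigma$ with $w_n(\xi)\neq0$ satisfies $\xi\sim B(\sigma)$ for exactly one $\D$. So Propositions \ref{real} and \ref{arch} show that $\log R_n$ is an affine function of $n$. The real logarithm is injective on $\Q_{>0}\otimes\Q$, whence $R_n=R_2(R_4/R_2)^{(n-2)/2}$. Now apply $\log_p$.
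\end{proof}

\section{Periods and $p$-adic uniformization}\label{periods}

Fix $\D$ and an embedding $\iota:E\to\bar\Q$ above $\sigma$. Let $\p\mid p$ be the prime induced by $\sigma$, and put $H=H(\p)$. The algebra $B(\p)$ is totally definite. There is an open immersion
\begin{equation}\label{punif}
H\backslash\M\times G^\p/U^\p\hookrightarrow(X\otimes_\sigma\C_p)^{\mathrm{an}}
\end{equation}
compatible with Hecke operators, and an \'etale $H$-equivariant period map $\pi:\M\to\mathbb P^1$. They are as follows.
\begin{itemize}
\item If $\p\in\D$, then $\M$ is Drinfeld's half plane for $F_\p$, the map $\pi$ is the inclusion, and \eqref{punif} is an isomorphism. This is the theorem of Cherednik and Drinfeld \cite{BZ}.
\item If $\p\notin\D$, then $X$ has good reduction and the image of \eqref{punif} is the supersingular locus \cite{Ca}. Here $\M$ consists of two copies of the Lubin--Tate disc of height two for $F_\p$, and $\pi$ is the surjective map of Gross and Hopkins \cite{GH}.
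\end{itemize}
In both cases \eqref{punif} comes from a $G$-equivariant uniformization of $X_\infty$ by a tower $\M_\infty$ with $\M_\infty/U_\p=\M$. The non-empty fibers of $\M_\infty\to\mathbb P^1$ are $G_\p$-torsors.

The torus $\T(F_\p)$ acts on the fibers over $0$ and $\infty$ through the action of $E_\p$ on the rational Tate module. By Skolem--Noether, each of these fibers has a point $m$ at which this action is the given embedding $\T(F_\p)\to G_\p$. Then $[m,1]$ is fixed by $\T(F)$, and the two tangent characters are inverse to each other. We may therefore take $y^\pm=[m^\pm,1]$ with $\pi(m^+)=0$ and $\pi(m^-)=\infty$.

At a point $x=[y^\pm g]$ of $X$, the function $u_x=(u\circ\pi)^{\pm1}$ is an analytic local parameter.

\begin{proposition}\label{period}
If $z$ is a local parameter at $x$ defined over $\bar\Q$, then
\[\frac{du_x}{dz}(x)\in\Omega_\sigma^{-1}\,\bar\Q^\times,\]
for any choice of $\Phi,\Phi'$ in the definition of $\Omega_\sigma$.
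\end{proposition}

\begin{proof}
We first construct a family of abelian varieties near $x$. Let $E$ act on $V=B(\sigma)$ by right multiplication. At each real place other than $\sigma$, give $V\otimes\R$ the complex structure coming from $E$ and $\Phi$. At $\sigma$, use left multiplication by the complex structure attached to a point of the half plane containing $x$. These Hodge structures are polarized by $\operatorname{Tr}_{F/\Q}\mathrm{Trd}(v\zeta\bar v')$, for a totally imaginary $\zeta\in E$ with suitable signs.

We obtain an abelian scheme $\mathcal A$, with an action of $E$ up to isogeny, over a finite \'etale cover $X'$ of the component of $x$. It is pulled back from a unitary Shimura curve of PEL type. Since a curve of genus at least two has at most one model over $\bar\Q$, the family is defined over $\bar\Q$, compatibly with $X$. Lift $x$ to $X'$. The decomposition $V=E\oplus jE$ shows that $\mathcal A_x$ is $E$-isogenous to $A\times A'$.

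The $\iota$-part of $H^1_\dR(\mathcal A/X')$ has rank two; here we take for $\iota$ the embedding in $\Phi$ above $\sigma$. Trivialize it formally at $x$ by the Gauss--Manin connection. Its Hodge line is then spanned by $\eta+u_0\eta'$, with $u_0\in z\bar\Q[[z]]$. Over $\C$, the function $u_0$ is a M\"obius coordinate whose zero and pole are the fixed points of $\T$. In particular it is a local parameter.

Choose $\tau\in\T(F)$ of infinite order. The element $g^{-1}\tau g$ fixes $y^\pm g$, and so induces an automorphism of $\bar\Q[[z]]$ whose multiplier is not a root of unity. By \eqref{cunif} it multiplies $u_0$ by a constant, and by \eqref{punif} it multiplies $u_x$ by a constant. A linearizing parameter is unique up to a scalar, so $u_x=Cu_0$ for some $C\in\C_p^\times$. It remains to show that $C\in\Omega_\sigma^{-1}\bar\Q^\times$.

Write $x=[m,g']$ in \eqref{punif}. Choose $\gamma\in H\setminus\T(F)$ very close to $1$ at $\p$, and let $x'=[\gamma m,g']$, lifted to a point of $X'$ near $x$. Then $u_x(x')\in\bar\Q^\times$, by the formula for the action of $\gamma$ on $\mathbb P^1$.

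On the other hand, $x'=[m,\gamma^{-1}g']$ is a Hecke translate of $x$. In the complex half plane it is thus a translate of $x$ by an element of $B(\sigma)^\times$. This element acts $E$-linearly on $V$, and gives an $E$-linear quasi-isogeny $\phi:\mathcal A_{x'}\to\mathcal A_x$. The class $\phi^*\eta$ spans the Hodge line at $x'$.

For $x'$ close enough to $x$, the two fibers have the same reduction, and parallel transport is the identification of both de Rham groups with the crystalline cohomology of that reduction \cite{BO}. So $\phi$ reduces to an $E$-linear self-quasi-isogeny of $\bar A\times\bar A'$. As $\mathrm{End}^0_E(\bar A)=E$ and $\mathrm{Hom}^0_E(\bar A',\bar A)=Eb$, we find
\[\phi^*\eta=\alpha\eta+\beta\Omega_\sigma\eta',\qquad\alpha,\beta\in\iota(E).\]
Since $u_0(x')$ is finite and non-zero, it lies in $\Omega_\sigma\bar\Q^\times$. Therefore $C=u_x(x')/u_0(x')\in\Omega_\sigma^{-1}\bar\Q^\times$.
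\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof}

We need the following counterpart of Proposition \ref{arch}, which is proved in Section \ref{local}.

\begin{proposition}\label{plocal}
Let $\iota:E\to\bar\Q$ lie above $\sigma$ and induce $\p$. There is $c\in\L$ such that, as $n\to\infty$ through even integers,
\[\log_p\iota J_{\D,n}=\sum_{\xi\sim B(\p)}w_n(\xi)\log_p\sigma\kappa(\xi)-2v_E\mu\log_p\Omega_\sigma+c+o(1).\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $\iota$. As $\D$ varies, $B(\p)$ runs once through the totally definite algebras which are split at the finite primes outside $\Sigma$. By Lemma \ref{orbital}, the sums over $\xi$ in Proposition \ref{plocal} therefore add up to $\sum_{\xi\in\Xi}w_n(\xi)\log_p\sigma\kappa(\xi)$.

Now sum over $\iota$, and recall that two embeddings $\iota$ lie above each $\sigma$. We get
\[\frac12\sum_\D\log_p\N_{E/\Q}J_{\D,n}=\sum_{\xi\in\Xi}w_n(\xi)\log_p\N\kappa(\xi)-2^{\#\Sigma}v_E\mu\sum_\sigma\log_p\Omega_\sigma+c+o(1)\]
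with $c\in\L$. Substitute this into Corollary \ref{transfer}. The sums over $\Xi$ cancel, and \eqref{volume} gives
\[\log_pA_n=2^{-d}\mu L_p(0)\sum_\sigma\log_p\Omega_\sigma+c_1+c_2n+o(1),\]
with $c_1,c_2\in\L$ independent of $n$. Since $n!\to0$ in $\Z_p$, Proposition \ref{plimit} yields
\[2^{-d}\mu L_p'(0)\equiv2^{-d}\mu L_p(0)\sum_\sigma\log_p\Omega_\sigma\pmod\L.\]
By Lemma \ref{mu}, the number $2^{-d}\mu L_p(0)$ is a non-zero rational, and we may divide by it.
\end{proof}

\section{Local terms at primes above $p$}\label{local}

It remains to prove Proposition \ref{plocal}. We keep the notation of Section \ref{periods}, omit $\iota$ and $\sigma$ from the formulas, and put $\psi=u\circ\pi$. After clearing a denominator independent of $n$, we may treat $f$ as a function.

\subsection{Unfolding}
We define divisors $\Delta$ and $\Delta_n$ on $\M$. If $\p\in\D$, both are $(0)-(\infty)$.

If $\p\notin\D$, the fibers of $\pi$ over $0$ and $\infty$ are copies of the vertex set of the tree of $G_\p$. Say that a vertex has \emph{level} $i$ if it is at distance $i$ from the vertex or edge stabilized by $\T(F_\p)$. The corresponding points are the quasi-canonical liftings of level $i$. Let $\Delta$ be the average of the points of level $0$ over $0$, minus the same average over $\infty$. Let $\Delta_n$ be the part of $\dv\psi$ of level at most $N=v_\p(p^n)$.

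In both cases, $\Delta$ and $\Delta_n$ are the $\T(F_\p)$-averages of the divisors defined by $1_{U_\p}$ and $h_{n,\p}$. (For ramified $\p$ we use here that $N$ is even.) We may take $\mathcal F=\T(F_\p)\times\mathcal F^\p$. For $g\in G^\p/U^\p$ put
\[a(g)=\int_{\mathcal F^\p}(1_{U^\p}*P(T_\l))(t^{-1}g)\,dt,\qquad b_n(g)=\int_{\mathcal F^\p}(h_n^\p*P(T_\l))(t^{-1}g)\,dt.\]
These functions are finitely supported, and their denominators are bounded independently of $n$. The divisor $Z_n$ is the image of $\sum_gb_n(g)\,\Delta_n\times\{g\}$. The pullback $f_g$ of $f$ to $\M\times\{g\}$ has divisor $\sum_{\gamma\in H}a(\gamma^{-1}g)\,\gamma\Delta$. If $b_n(g)\neq0$, then no $\gamma\in\T(F)j$ occurs in this sum, by the choice of $h_{n,\n}$.

\begin{lemma}\label{recip}
As $n\to\infty$, uniformly in $g$ with $b_n(g)\neq0$,
\[\log_pf_g^*(\Delta_n)=\sum_{\gamma\in H}a(\gamma^{-1}g)\log_p\psi^*(\gamma\Delta)+o(1).\]
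\end{lemma}

Here leading coefficients are taken with respect to the pullbacks of the chosen algebraic parameters. We prove the lemma in the next two subsections.

\begin{proof}[Proof of Proposition \ref{plocal}]
Multiply the formula of Lemma \ref{recip} by $b_n(g)$ and sum over $g$. By the ultrametric inequality, the error remains $o(1)$. The weight of $\gamma$ becomes
\[\sum_gb_n(g)a(\gamma^{-1}g)=\iint_{(\mathcal F^\p)^2}\tilde h_n^\p(t^{-1}\gamma t')\,dt\,dt',\]
to which \eqref{unfold} applies with the factor at $\p$ omitted.

If $\xi(\gamma)\neq0,1$, then $\psi^*(\gamma\Delta)=\kappa(\xi(\gamma))$ by \eqref{cross}. By Lemma \ref{orbital}, restoring the factor at $\p$ changes only terms with $v_\p(\xi)<-v_\p(p^n)$. For these, $\kappa(\xi)=1+(\xi-1)^{-1}$ tends to $1$ uniformly. So these $\gamma$ contribute $\sum_{\xi\sim B(\p)}w_n(\xi)\log_p\kappa(\xi)+o(1)$.

The elements of $\T(F)$ fix $\Delta$. Their contribution is a finite sum independent of $n$, of total weight $v_E\mu$. Each $\log_p\psi^*(\Delta)$ is an average of values $\log_p(du_x/dz)(x)$ at points over $0$, plus such an average at points over $\infty$. By Proposition \ref{period}, it is congruent to $-2\log_p\Omega_\sigma$ modulo $\L$.
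\end{proof}

\subsection{The Drinfeld half plane}
\begin{proof}[Proof of Lemma \ref{recip} for $\p\in\D$]
Consider the product
\[\Theta_g(u)=\prod_{\gamma\in H}\left(\frac{u-\gamma0}{u-\gamma\infty}\right)^{a(\gamma^{-1}g)},\]
with each factor scaled to take the value $1$ at an auxiliary point. It is a finite product of theta functions for the Schottky group $H\cap gU^\p g^{-1}$. Hence it converges, has the same divisor as $f_g$, and the collection $(\Theta_g)_g$ is $H$-invariant up to constants \cite[Ch.~II]{GP}.

Thus $(f_g/\Theta_g)_g$ lies in the group of $H$-invariant classes of invertible functions on $\M\times G^\p/U^\p$ modulo locally constant ones. This group is finitely generated, since it embeds in the integral harmonic cochains on a finite graph \cite{GP}. So it is killed by $P_1(T_\l)$ for some non-zero polynomial $P_1$.

The construction commutes with $T_\l$. If $P=P_0P_1$, where $P_0(T_\l)$ already kills the Picard group, it follows that each $f_g/\Theta_g$ is constant. Evaluating $\Theta_g$ at $(0)-(\infty)$ gives the lemma, with no error term.
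\end{proof}

\subsection{The Lubin--Tate disc}
\begin{proof}[Proof of Lemma \ref{recip} for $\p\notin\D$]
We may assume that $P(T_\l)$ kills the finite dimensional space of divisors supported on the supersingular points of the special fiber. Then $D$ reduces to zero. After scaling $f$ on each geometric component, its reduction is the constant $1$.

Work on one of the two discs of $\M\times\{g\}$, with its usual coordinate $x$. Write $|\cdot|_R$ for the supremum norm on the circle $|x|=R$. By Weierstrass preparation, $f_g-1$ is a constant of absolute value less than $1$, times an integral power series, divided by a distinguished polynomial. There are only finitely many supersingular discs, and $H$ preserves the circles of radius near $1$. Hence there are $R_0,\theta<1$, independent of $g$, with
\begin{equation}\label{near}
|f_g-1|_R\leq\theta\qquad(R_0\leq R<1).
\end{equation}
In particular $\log_pf_g$ is analytic and uniformly bounded on these circles.

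Put $q=\N\p$. At a quasi-canonical lifting of level $i\geq1$, the valuation $v_\p(x)$ is $1/((q+1)q^{i-1})$ in the inert case, and $1/(2q^i)$ in the ramified case. It is larger at level $0$ \cite{Gr86}. So we can choose radii $R_n\to1$ such that the part of $\dv\psi$ in $|x|\leq R_n$ is the part of $\Delta_n$ on our disc, with no point on the circle $|x|=R_n$.

For $R=R_n$ and $n$ large, we have Weil reciprocity with a boundary term:
\begin{equation}\label{weil}
\sum_{|x|<R}\big(\ord_x\psi\cdot\log_pf_g^*(x)-\ord_xf_g\cdot\log_p\psi^*(x)\big)=\operatorname{Res}_{|x|=R}\Big(\log_pf_g\cdot\frac{d\psi}{\psi}\Big).
\end{equation}
To check this, factor $f_g$ as a unit on the closed disc times $\prod(1-\beta/x)^{m_\beta}$, where $\sum m_\beta=0$ by \eqref{near}. Factor $\psi$ as a unit times powers of linear polynomials. For each pair of factors, \eqref{weil} is Cauchy's formula, after an integration by parts when the factor of $\psi$ is a unit. The left side does not depend on the local parameters.

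It remains to show that the right side of \eqref{weil} tends to $0$. By \cite{GH}, we have $\psi=\phi_1/\phi_0$, where $\phi_0,\phi_1$ are analytic on the open disc, have no common zero, and are defined over a discretely valued field. As $\pi$ is \'etale, the Wronskian $W=\phi_0\phi_1'-\phi_1\phi_0'$ has no zeros, so $|W|_R$ is constant. The function $\phi_0\phi_1$ has infinitely many zeros, so it is unbounded. Therefore
\[|\psi'/\psi|_R=|W|_R/|\phi_0\phi_1|_R\longrightarrow0\qquad\text{as }R\to1.\]
Together with \eqref{near}, this shows that the residue tends to $0$ uniformly in $g$. Adding \eqref{weil} over the two discs proves the lemma.
\end{proof}

\end{document}
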